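\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
{\theorembodyfont{\rmfamily}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
}

\newcommand{\qed}{\hfill \mbox{\raggedright \rule{.07in}{.1in}}}
\newenvironment{proof}{\vspace{1ex}\noindent{\bf Proof}\hspace{0.5em}}{\hfill\qed\vspace{1ex}}
\newenvironment{pfof}[1]{\vspace{1ex}\noindent{\bf Proof of #1}\hspace{0.5em}}{\hfill\qed\vspace{1ex}}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\eps}{\epsilon}
\newcommand{\bv}{\bar\varphi}
\newcommand{\Deg}{\operatorname{Deg}}
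\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Sharp mixing rates for geodesic flows on \\ all smooth nonpositively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the leading term of the correlation function, for Liouville measure and smooth observables, of the geodesic flow on an arbitrary closed $C^\infty$ surface of nonpositive curvature and genus at least two whose flow is not Anosov.

Correlations always decay at least as fast as $1/t$, and this rate is attained exactly when the surface contains a flat cylinder. If the curvature vanishes to finite order along the flat geodesics, and $m$ is the largest order, then the rate is exactly $t^{-(1+4/m)}$. In both cases the coefficient is an explicit quasiperiodic function of $t$. In particular, a flow that mixes faster than $t^{-3}$ is Anosov and mixes exponentially. No symmetry, genericity or Diophantine condition is assumed.
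\end{abstract}

\paragraph{AMS Subject Classifications:} 37A25, 37D25, 37D40, 60K05

\vspace{-3ex}
\paragraph{Keywords:} Geodesic flows, nonpositive curvature, operator renewal theory, sharp mixing rates.

\section{Introduction}
\label{sec-intro}

The subject of this paper is the rate of mixing for geodesic flows in nonpositive curvature. We first recall the general theory of slowly mixing systems, and then turn to geodesic flows.

For nonuniformly hyperbolic maps, Young~\cite{Young98,Young99} bounded the decay of correlations in terms of the tail of a return time. Sarig~\cite{Sarig} and Gou\"ezel~\cite{Gouezel} used operator renewal theory to show that the polynomial bounds are sharp. Melbourne \& Terhesiu~\cite{MT} developed this theory in continuous time. They found the leading term of the correlation function for typical semiflows with indifferent periodic orbits, when the observables are supported away from those orbits. Upper bounds for invertible flows are due to B\'alint, Butterley \& Melbourne~\cite{BBM}; see also~\cite{M18}. These results start from a Gibbs-Markov model for the flow.

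Geodesic flows on closed surfaces of curvature $K\le0$ are the classical examples of nonuniformly hyperbolic flows. Call a geodesic {\em flat} if $K$ vanishes along it. If there are no flat geodesics, then the flow is Anosov~\cite{Eberlein73} and mixes exponentially~\cite{Dolgopyat98a,Liverani}. In genus at least two, Pesin~\cite{Pesin} proved ergodicity off the set of flat geodesics. The long-standing problem of showing that this set has measure zero was solved recently by Rodriguez Hertz, Rodriguez Hertz \& Wu~\cite{RRW}.

The explicit rates in the literature concern special surfaces. Lima, Matheus \& Melbourne~\cite{LMM1} considered surfaces with one flat closed geodesic, surrounded by a surface of revolution with profile $1+|s|^r$. They proved the upper bound $O(t^{-(r+2)/(r-2)+\eps})$ and conjectured that the optimal rate is given by $\eps=0$. In~\cite{LMM2} they treated a class of surfaces with a flat cylinder.

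Here we find the rate, together with the leading coefficient, for every smooth surface. The possible polynomial exponents are
\[
3,\ 2,\ \tfrac53,\ \tfrac32,\ \dots,\ 1+\tfrac2j,\ \dots\quad\text{and}\quad 1.
\]

\subsection{Illustrative examples}

Let $g_t$ be the geodesic flow on a surface $S$ of area $|S|$, let $\mu$ be the Liouville probability measure, and set
\[
\rho_{v,w}(t)=\int v\;w\circ g_t\,d\mu-\int v\,d\mu\int w\,d\mu .
\]
In the examples below, $v$ and $w$ are smooth, have mean $1$, and vanish on vectors tangent to flat geodesics. The theorems in Section~\ref{sec-main} have no such restrictions on the means or the supports.

\vspace{-2ex}
\paragraph{Analytic surfaces}
Suppose that $S$ is real analytic and that the flow is not Anosov. Let $m$ be the largest order to which $K$ vanishes along a flat geodesic. Then
\[
\rho_{v,w}(t)\sim c\,t^{-(1+4/m)}
\]
with an explicit constant $c>0$. The same holds for smooth surfaces whenever $m<\infty$. Taking $m=r-2$ confirms the conjecture in~\cite{LMM1} for the $C^\infty$ surfaces in their family, where $r$ is an even integer.

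\vspace{-2ex}
\paragraph{Flat cylinders}
Suppose that $S$ has one maximal flat cylinder, of circumference $\ell$ and width $h>0$. Whatever the geometry outside the cylinder,
\[
\rho_{v,w}(t)\sim \frac{\ell h^2}{\pi|S|}\,\frac1t .
\]

\vspace{-2ex}
\paragraph{Intermediate rates}
Suppose that $S$ has just one flat geodesic, of length $\ell$, and that $K=-e^{-1/|y|}$ at small distance $|y|$ from it. Then
\[
\rho_{v,w}(t)\sim \frac{\ell}{\pi|S|}\,\frac1{t(\log t)^2}.
\]

\subsection{Ingredients of the proofs}

The proofs have four components.
\begin{itemize}
\item[(i)] The operator renewal estimates of~\cite{MT}. Together with the treatment of stable directions in~\cite{BBM}, they show that correlations are dominated by orbits that do not return to a cross-section. The corresponding principle for Lorentz gases was conjectured by Dettmann~\cite{Dettmann}.
\item[(ii)] A description of the flat geodesics (Proposition~\ref{prop-bands}; compare \cite[Question~6.2.1]{BM} and the conjecture stated in~\cite{WLW}). Wu~\cite{Wu} obtained it when $\{K<0\}$ has finitely many components. We need it without this hypothesis, so we include a proof. The proof is a quantitative form of the strip widening argument of Cao \& Xavier~\cite{CX}. The role of the zeros of $K$ of infinite order appears also in~\cite{LiuLiu}.
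\item[(iii)] Distortion estimates that are uniform over arbitrarily long passages near flat geodesics. Gerber \& Wilkinson~\cite{GW} proved related estimates under a finite order hypothesis, and~\cite{LMM1} uses these together with the Clairaut integral. In general neither is available. Our substitute is the distance between a geodesic and its own translate by a deck transformation, which is almost a Jacobi field (Lemma~\ref{lem-J}).
\item[(iv)] A Gibbs-Markov first return map with sharp tails, built from the lifts of a simple closed geodesic. Approximate eigenfunctions are excluded by means of the temporal distance function, following~\cite{Dolgopyat98b,M18}.
\end{itemize}

The main results are stated in Section~\ref{sec-main}, and the proofs occupy three parts. Part~\ref{part-renewal} deals with~(i), and Part~\ref{part-geom} with~(ii) and~(iii). These two parts are independent of each other. Part~\ref{part-rates} contains~(iv) and completes the proofs.

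\paragraph{Notation}
Both $a\ll b$ and $a=O(b)$ mean that $|a|\le Cb$ for a constant $C$, and $a\asymp b$ means that $a\ll b\ll a$.

\section{Statement of the main results}
\label{sec-main}

\paragraph{Surfaces}
Throughout, $S$ is a closed connected oriented surface of genus at least two, with a $C^\infty$ metric such that $k=-K\ge0$. (Nonorientable surfaces are handled by passing to the double cover.) Let $M=T^1S$, and write $\gamma_\omega$ for the geodesic with initial vector $\omega$. Let $\Deg\subset M$ be the set of vectors tangent to flat geodesics, and let $\Reg=M\setminus\Deg$. The universal cover of $S$ is $X$, with ideal boundary $\partial X$ and deck group $\Gamma$. We use standard facts about nonpositive curvature from~\cite{Ballmann,Eberlein01}, in particular convexity of the distance function.

\paragraph{Bands}
Take an oriented flat closed geodesic of length $\ell$, and let $\tau\in\Gamma$ be the primitive element that translates a lift of it forwards. The geodesics parallel to this lift are axes of $\tau$ and fill a flat strip of width $h\in[0,\infty)$. Their tangent vectors project to a compact invariant set $B\subset\Deg$, which we call a {\em band}. Thus a maximal flat cylinder gives two bands, one for each orientation. Distinct bands are disjoint.

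We use Fermi coordinates $(x,y)$ on $X$ in which the strip is $0\le y\le h$ and $\tau(x,y)=(x+\ell,y)$. Let $\psi$ be the angle between a vector and the $x$-direction. Then $(x\bmod\ell,y,\psi)$ are coordinates on $M$ near $B=\{0\le y\le h,\ \psi=0\}$.

The {\em order} $m=m_B$ of $B$ is the least integer such that $\partial_y^mk(\cdot,0)\not\equiv0$. If there is none, as happens when $h>0$, then $m=\infty$. Since $k\ge0$, we have $m\in\{2,4,6,\dots,\infty\}$.

\begin{prop} \label{prop-bands}
The set $\Deg$ is a finite union of bands.
\end{prop}

Set $U_\delta(B)=\{-\delta<y<h+\delta,\ |\psi|<\delta\}$ and $U_\delta=\bigcup_BU_\delta(B)$. Fix $\delta_0>0$ small, so that in particular the sets $U_{\delta_0}(B)$ have disjoint closures, and write $U=U_{\delta_0}$. Define
\[
N_t(B)=\{\omega\in M: g_u\omega\in U_{\delta_0}(B)\text{ for }0\le u\le t\},\qquad p_B(t)=\mu(N_t(B)),
\]
and $N_t=\bigcup_BN_t(B)$.

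\paragraph{Observables}
For $v:M\to\R$ continuous, let $v_B(x)=\int_0^1v(x,hy,0)\,dy$ be the average of $v$ across the band $B$. Given $v$ and $w$, define the $\ell$-periodic function
\[
P_B(t)=\frac1\ell\int_0^\ell v_B(x)\,w_B(x+t)\,dx .
\]

We suppose that the flow is not Anosov, so that there is at least one band, and set
\[
\beta=2+\frac{4}{\max_Bm_B}\in[2,4].
\]

\begin{thm}[Correlations] \label{thm-main}
For any $\eps\in(0,\frac12)$ there exists $N\ge1$ such that the following hold for all $v,w\in C^N(M)$ of mean zero.
\begin{itemize}
\item[(a)] For $t>1$,
\[
\rho_{v,w}(t)=\int_{N_t}v\;w\circ g_t\,d\mu+O\bigl(\|v\|_{C^N}\|w\|_{C^N}\,t^{-(\beta-\eps)}\bigr).
\]
\item[(b)] As $t\to\infty$,
\[
\rho_{v,w}(t)=\sum_Bp_B(t)\bigl(P_B(t)+o(1)\bigr).
\]
\end{itemize}
\end{thm}

General observables are covered by subtracting their means. To describe the weights $p_B$, let $\Omega(y)$ be the integral of $k$ over the annulus in $X/\langle\tau\rangle$ between the strip and the level $y$. Let $h(t)$ be the length of the interval $\{y:\Omega(y)\le t^{-2}\}$.

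\begin{thm}[Weights] \label{thm-weights}
Let $B$ be a band of length $\ell$, width $h$ and order $m$.
\begin{itemize}
\item[(a)] Suppose that $m<\infty$. Set $b=2+4/m$ and $k_B=\frac{1}{(m+1)!\,\ell}\int_0^\ell\partial_y^mk(x,0)\,dx$. Then
\[
p_B(t)\sim\frac{2^{b/2}(I_+^b+I_-^b)\,\ell}{\pi(b-1)|S|}\Bigl(\frac{m+2}{k_B}\Bigr)^{2/m}\,t^{-(1+4/m)},
\]
where $I_+=\int_0^\infty(z^{m+2}+1)^{-1/2}\,dz$ and $I_-=\int_1^\infty(z^{m+2}-1)^{-1/2}\,dz$.
\item[(b)] Suppose that $m=\infty$. Then for any $\eps\in(0,1)$,
\[
(1-o(1))\,h(t^{1+\eps})^2\le \frac{2\pi|S|}{\ell}\,t\,p_B(t)\le(1+o(1))\,h(t^{1-\eps})^2 .
\]
In particular, if $h>0$ then $p_B(t)\sim \ell h^2/(2\pi|S|\,t)$. If $h=0$, then $p_B(t)=o(1/t)$ and $p_B(t)\gg t^{-(1+\eps)}$ for all $\eps>0$.
\end{itemize}
\end{thm}

\begin{cor} \label{cor-main}
Let $S$ be any surface as above, Anosov or not.
\begin{itemize}
\item[(a)] $\rho_{v,w}(t)=O(1/t)$ for all smooth $v,w$. This improves to $o(1/t)$ for all smooth $v,w$ if and only if $S$ contains no immersed flat cylinder.
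\item[(b)] If $\rho_{v,w}(t)=o(t^{-3})$ for all smooth $v,w$, then the flow is Anosov.
\item[(c)] If $v$ is smooth with mean zero, and $\bar v_B$ is the mean of $v_B$, then
\[
\lim_{t\to\infty}\frac{1}{t\log t}\int_M\Bigl(\int_0^tv\circ g_u\,du\Bigr)^2d\mu=\frac{1}{\pi|S|}\sum_B\ell_Bh_B^2\,\bar v_B^2 .
\]
\end{itemize}
\end{cor}

\begin{rmk}
As in~\cite{BBM,LMM1,MT}, the method requires smoothness of the observables, and we do not treat H\"older observables. We also use that the metric is $C^\infty$, so the finitely smooth examples in~\cite{LMM1} are not covered.
\end{rmk}

\part{Operator renewal theory for general observables}
\label{part-renewal}

In this part, we prove an abstract version of Theorem~\ref{thm-main}(a).

\section{The no-return term}
\label{sec-renewal}

\paragraph{Gibbs-Markov flows}
Let $\cA$ be a countable set, and let $F$ be the shift on $Y=\cA^\Z$ with invariant probability measure $\nu$. Let $(\bar Y,\bar\nu)$ be the one-sided quotient, obtained by keeping the coordinates $y_i$, $i\ge0$. For $z,z'\in\bar Y$, let $s(z,z')$ be the first index where they differ. For $\theta\in(0,1)$, let $\cF_\theta$ be the Banach space of functions on $\bar Y$ that are Lipschitz for the metric $\theta^{s(z,z')}$.

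We assume that the transfer operator on $(\bar Y,\bar\nu)$ has the form $Rf(z)=\sum_{a\in\cA}e^{p(az)}f(az)$, and that $\varphi:\bar Y\to\R$ is a roof function with $\inf\varphi>0$. We require that for some $\theta\in(0,1)$ and $\beta\ge2$, uniformly in $a\in\cA$,
\begin{equation} \label{eq-GM}
|p(az)-p(az')|+|\varphi(az)-\varphi(az')|\ll\theta^{s(z,z')},\qquad \nu(\varphi>t)\ll t^{-\beta}.
\end{equation}
Let $F_t$ be the suspension flow on $Y^\varphi$, with invariant probability measure $\nu^\varphi=(\nu\times{\rm Leb})/\bv$, where $\bv=\int\varphi\,d\nu$. Write $\varphi_n$ for the Birkhoff sums of $\varphi$.

\begin{defn}[{\cite[Section~2]{BBM}}] \label{def-approx}
Let $\cA_0\subset\cA$ be finite. There are {\em approximate eigenfunctions} in $\cF_\theta$ on $\cA_0^\N$ if there are arbitrarily large $\alpha,\xi$ with the following property. Along a sequence $|b|\to\infty$, there exist $c_b\in\R$ and $f_b\in\cF_\theta$, with $|f_b|\equiv1$ and Lipschitz constant $O(|b|)$, such that for $n=[\xi\log|b|]$,
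\[
|e^{ib\varphi_n}f_b\circ F^n-e^{ic_b}f_b|\ll|b|^{-\alpha}\quad\text{on }\cA_0^\N .
\]
We say that approximate eigenfunctions are {\em absent} if, for some $\cA_0$, this fails for every $\theta\in(0,1)$.
\end{defn}

For $v:Y^\varphi\to\R$ and $u\in\R$, write $v(y,u)=v(F_u(y,0))$. Let $\|v\|_N$ be the least $C$ such that, for $0\le j\le N$,
\[
|\partial_u^jv|\le C,\qquad|\partial_u^jv(y,u)-\partial_u^jv(y',u)|\le C\theta^n,
\]
whenever $y_i=y_i'$ for $|i|\le n$ and $0\le u\le\varphi(y)+1$. Let
\[
E_t=\{(y,u)\in Y^\varphi:0\le u<\varphi(y)-t\}
\]
be the set of points that do not return to $Y$ by time $t$.

\begin{thm} \label{thm-renewal}
Assume~\eqref{eq-GM} and absence of approximate eigenfunctions. For any $q\in(1,\beta)$ there exists $N\ge1$ such that
\[
\int_{Y^\varphi}v\;w\circ F_t\,d\nu^\varphi=\int_{E_t}v\;w\circ F_t\,d\nu^\varphi+O(\|v\|_N\|w\|_N\,t^{-q})
\]
for all $v,w$ of mean zero and all $t>1$.
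\end{thm}

Define $\hat R(s)f=R(e^{-s\varphi}f)$ and $\hat T(s)=(I-\hat R(s))^{-1}$. Let $\cR_q$ denote the class of Fourier transforms of Banach space valued functions on $\R$ that are $O((1+|t|)^{-q})$. For $q>1$, this class is closed under products. We use the following known estimates.

\begin{lemma} \label{lem-known}
Let $q\in(1,\beta)$, and regard $\hat R$ and $\hat T$ as operators on $\cF_{\theta_1}$ with $\theta_1$ close enough to $1$. Let $\chi_0$ be a $C^\infty$ function with sufficiently small support that equals $1$ near $0$.
\begin{itemize}
\item[(a)] $\hat T$ is continuous on $\{0\le\Re s\le1\}\setminus\{0\}$. Near $0$ in this set, $\|\hat T(s)\|\ll|s|^{-1}$ and $\|\hat R(s)-R\|\ll|s|$.
\item[(b)] $\chi_0(b)\,b\,\hat T(ib)$ and $\chi_0(b)\,b^{-1}(\hat R(ib)-R)$ lie in $\cR_q$.
\item[(c)] $(1-\chi_0(b)^2)\,b^{-N}\hat T(ib)$ lies in $\cR_q$ for $N$ large.
\end{itemize}
\end{lemma}

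For~(a), see~\cite[Section~4.1]{BBM}. Part~(b) is~\cite[Lemmas~13.1 and~13.3]{MT}. Part~(c) follows by integration by parts~\cite[Proposition~14.1]{MT} from the Dolgopyat estimate~\cite[Corollary~8.10]{M18}, which states that the local $C^q$ norms of $b\mapsto\hat T(ib)$ grow at most polynomially.

\begin{pfof}{Theorem~\ref{thm-renewal}}
Suppose that $\|v\|_N=\|w\|_N=1$ and $t>2$.

\vspace{1ex}\noindent{\em Step 1: a smooth decomposition.}
Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Set
\[
v^0(y,u)=\bigl(\chi(u)-\chi(u-\varphi(y))\bigr)v(y,u),
\]
and define $w^0$ in the same way. These functions are supported in $0\le u\le\varphi(y)+1$, and $w(y,u)=\sum_{n\in\Z}w^0(F^ny,u-\varphi_n(y))$, with the same identity for $v$. Hence
\[
\bv\int v\;w\circ F_t\,d\nu^\varphi=\sum_{n\ge0}C_n(t),\qquad C_n(t)=\int_Y\int_\R v^0(y,u)\,w^0(F^ny,u+t-\varphi_n(y))\,du\,d\nu .
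\]
The cutoff equals $1$ for $1\le u\le\varphi(y)$, so
$C_0(t)=\bv\int_{E_t}v\;w\circ F_t\,d\nu^\varphi+O(\nu(\varphi\ge t-1))$.
It remains to show that $\sum_{n\ge1}C_n(t)\ll t^{-q}$.

\vspace{1ex}\noindent{\em Step 2: dependence on the past.}
For $j\ge0$, let $\pi_j:Y\to Y$ replace all coordinates of index less than $-j$ by a fixed symbol. Put $\Delta_0f=f\circ\pi_0$ and $\Delta_jf=f\circ\pi_j-f\circ\pi_{j-1}$. Then $w^0=\sum_jw_j$, where $w_j=\Delta_jw^0$ is supported in $0\le u\le\varphi(y)+1$. Both $w_j$ and its first $N$ derivatives in $u$ are $O(\theta^j)$. Let $C_{n,j}$ be $C_n$ with $w^0$ replaced by $w_j$.

For fixed $y$, the integrand in $C_{n,j}(t)$ vanishes unless $\varphi_{n+1}(y)\ge t-1$. Its support in $u$ has length at most $\min\{\varphi(y),\varphi(F^ny)\}+1$. Therefore
\[
|C_{n,j}(t)|\ll\theta^j\sum_{i=0}^n\int_Y\min\{\varphi,\varphi\circ F^n\}\,1_{\{\varphi\circ F^i\ge(t-1)/(n+1)\}}\,d\nu .
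\]
If $n\ge1$, then one of the indices $0,n$ differs from $i$. By~\eqref{eq-GM}, the joint distribution of two distinct coordinates is bounded by a constant times the product distribution. So $|C_{n,j}(t)|\ll\theta^jn^{\beta+1}t^{-\beta}$, and the terms with $1\le n\le j$ contribute $O(t^{-\beta})$ in total. We are left with $H=\sum_{j\ge0}\sum_{n>j}C_{n,j}$, which defines a bounded continuous function on $\R$ vanishing for $t<-1$.

\vspace{1ex}\noindent{\em Step 3: the renewal formula.}
For $u\in\R$, let $f_u(y)=v^0(y,\varphi(y)-u)$. Define functions on $\bar Y$ by
\[
V(u)=\sum_{j\ge0}R^{j+1}\bigl((\Delta_jf_u)\circ F^j\bigr),\qquad W(u)(y)=\sum_{j\ge0}w_j(F^jy,u-\varphi_j(y)).
\]
Both vanish for $u<-1$, and $\int V(u)f\,d\bar\nu=\int f_u\;f\circ F\,d\nu$ for $f\in L^1(\bar Y)$.

Suppose that $s(z,z')=n$. At corresponding preimages of $z,z'$ under $F^{j+1}$, the values of $(\Delta_jf_u)\circ F^j$ are $O(\theta^j)$ and differ by $O(\min\{\theta^j,\theta^n\})=O(\theta^{j/2}\theta^{n/2})$. They vanish unless $\varphi\circ F^j\ge u$. Taking $\theta_1\ge\theta^{1/2}$ and using~\eqref{eq-GM}, we obtain
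\[
\|V(u)\|_{\cF_{\theta_1}}\ll(1+|u|)^{-\beta}.
\]
Also, for $0\le i\le N$,
\[
\|\partial_u^iW(u)\|_{L^1}\ll\sum_j\theta^j\nu(\varphi_{j+1}\ge u-1)\ll(1+|u|)^{-\beta},\qquad u\ge0.
\]
Let hats denote Laplace transforms. For $\Re s>0$ and $n>j$, a change of variables gives $\hat C_{n,j}(s)=\int\hat R(s)^{n-j-1}\hat V(s)\,\hat W_j(s)\,d\bar\nu$, where $W_j$ is the $j$th term of $W$. Summing,
\[
\hat H(s)=\int_{\bar Y}\hat T(s)\hat V(s)\;\hat W(s)\,d\bar\nu .
\]

\vspace{1ex}\noindent{\em Step 4: inversion.}
Let $Pf=\int f\,d\bar\nu$ and $Z=\sum_{n\ge0}(R^n-P)$, so that $I-P=Z(I-R)=(I-R)Z$. Then
\begin{equation} \label{eq-T}
\hat T=P\hat TP+Z\bigl(I+(\hat R-R)\hat T\bigr)+P\bigl(I+\hat T(\hat R-R)\bigr)Z .
\end{equation}
The scalar functions $v_*=PV$ and $w_*=PW$ are $O((1+|u|)^{-\beta})$. They have integral zero, because $v$ and $w$ have mean zero. The first term in~\eqref{eq-T} contributes $(sP\hat T1)\cdot s^{-1}\hat v_*\hat w_*$ to $\hat H$. Here $s^{-1}\hat v_*\hat w_*$ is the transform of $v_{**}\star w_*$, where $v_{**}(u)=\int_{-1}^uv_*\ll(1+|u|)^{1-\beta}$. Split the convolution as
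\[
v_{**}(t)\int_{u\le t/2}w_*(u)\,du+\int_{u\le t/2}\bigl(v_{**}(t-u)-v_{**}(t)\bigr)w_*(u)\,du+\int_{u>t/2}v_{**}(t-u)w_*(u)\,du .
\]
The first term is $O(t^{2-2\beta})$ and the others are $O(t^{-\beta}\log t)$. Since $\beta\ge2$, the function $s^{-1}\hat v_*\hat w_*$ is bounded near $0$ and lies in $\cR_q$ on the imaginary axis.

By~\eqref{eq-T} and Lemma~\ref{lem-known}(a), $\hat H$ is bounded near $0$ and is continuous up to the imaginary axis elsewhere. Hence $\hat H(ib)$ is the Fourier transform of $H$. By~\eqref{eq-T} and Lemma~\ref{lem-known}(b), $\chi_0^2\hat H\in\cR_q$. Since $b^N\hat W(ib)\in\cR_q$, Lemma~\ref{lem-known}(c) gives $(1-\chi_0^2)\hat H\in\cR_q$. So $H(t)\ll t^{-q}$.
\end{pfof}

\part{Geometric estimates}
\label{part-geom}

In this part, we study orbits near a band, prove Proposition~\ref{prop-bands}, and deduce uniform distortion estimates.

\section{Excursions near a band}
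\label{sec-exc}

Fix a band $B$ and a small $\delta>0$, and set $a=2/m\in[0,1]$. In Fermi coordinates the metric is $G^2dx^2+dy^2$, where $G_{yy}=kG$, and $G=1$, $G_y=0$ on the strip. The flow and the measure are given by
\begin{equation} \label{eq-flow}
\dot x=\frac{\cos\psi}{G},\quad\dot y=\sin\psi,\quad\dot\psi=\frac{G_y}{G}\cos\psi,\qquad d\mu=\frac{G\,dx\,dy\,d\psi}{2\pi|S|}.
\end{equation}
Note that $G_y$ is nondecreasing in $y$ and that $\Omega(y)=\int_0^\ell|G_y(x,y)|\,dx$. Since the strip is maximal, $\Omega(y)>0$ for $y\notin[0,h]$.

Let $Z(y)$ be the smallest region $\{y_1\le y'\le y_2\}$ containing the strip and the level $y$. It is a convex subset of $X$. If $m<\infty$, then $\Omega(y)\asymp|y|^{m+1}$ for small $y$. If $m=\infty$, then for any $\eps>0$ and $y\in[-\delta,h+\delta]$,
\begin{equation} \label{eq-interp}
k+|\nabla k|\ll\Omega(y)^{1-\eps}\quad\text{on }Z(y).
\end{equation}
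To see this for $y>h$, replace $k$ by zero below the level $h$. The resulting function is $C^\infty$. Now interpolate its $C^1$ norm on $(\R/\ell\Z)\times[y-1,y]$ between its $L^1$ norm and a $C^N$ norm with $N$ large.

\begin{lemma} \label{lem-exc}
Suppose that an orbit lies in $\overline{U_\delta(B)}$ for $0\le t\le T$, where $T\le\infty$. Set $r=r(t)=1+\min\{t,T-t\}$. Then, uniformly in the orbit,
\[
\Omega(y(t))\ll r^{-2},\qquad|y(t)|\ll r^{-a},\qquad|\psi(t)|\ll r^{-1-a}.
\]
Moreover, for any $\eps>0$ we have $k+|G-1|\ll r^{-2+\eps}$ and $|\nabla k|\ll r^{-2+a+\eps}$ on $Z(y(t))$.
\end{lemma}

\begin{proof}
We may suppose that $T<\infty$ and that $r$ is large. Let $y(t)>h$; the case $y(t)<0$ is symmetric. By~\eqref{eq-flow}, $y$ is convex while it exceeds $h$, so it does not decrease as we move away from $t$ in one of the two time directions. In that direction, $|\psi|$ increases by an amount $\gg\Omega(y(t))$ in each time interval of length $2\ell$. Integrating,
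\begin{equation} \label{eq-Omega}
r^2\,\Omega(y(t))\ll|y(t')|\quad\text{for one of the times }t'=t\pm r/2.
\end{equation}
This gives the first estimate.

The second estimate is trivial if $m=\infty$. Otherwise let $A=\max_tr(t)^a|y(t)|$. Since $a(m+1)=2+a$ and $r(t')\ge r/2$, it follows from~\eqref{eq-Omega} that $A^{m+1}\ll A+1$. So $A$ is bounded.

Next suppose that $\psi(t)>0$, say. By~\eqref{eq-flow}, $\psi\ge\psi(t)$ on $[t,T]$ if $y(t)\ge0$, and on $[0,t]$ if $y(t)<0$. Hence $r\psi(t)\ll|y(t')-y(t)|\ll r^{-a}$ for one of $t'=t\pm r/2$.

The last statement follows from Taylor's theorem if $m<\infty$, and from~\eqref{eq-interp} if $m=\infty$.
\end{proof}

In particular, the orbit is close to $B$ whenever $r(t)$ is large.

\begin{cor} \label{cor-flux}
We have $p_B(t)\ll t^{-1-2a}$ and $p_B(t)-p_B(t+1)\ll t^{-2-2a}$. If $Q$ is compact and disjoint from $B$, then $\mu(Q\cap N_t(B))\ll t^{-2-2a}$.
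\end{cor}

\begin{proof}
On $g_{t/2}N_t(B)$ we have $|y|\ll t^{-a}$ and $|\psi|\ll t^{-1-a}$, which gives the first estimate. Next, $p_B(t)-p_B(t+c)$ is the measure of the set of vectors in $N_t(B)$ whose orbit leaves $U_{\delta_0}(B)$ during $[-c,0]$. This is nonincreasing in $t$, so $p_B(t)-p_B(t+1)\ll t^{-1}p_B(t/2)$. By Lemma~\ref{lem-exc}, the same set contains $Q\cap N_t(B)$ when $t\ge c$ and $c$ is large.
\end{proof}

The next result is close to results in~\cite{Wu,WLW}.

\begin{lemma} \label{lem-ray}
If $g_t\omega\in\overline{U_\delta(B)}$ and $k(\gamma_\omega(t))=0$ for all $t\ge0$, then $\omega\in B$.
\end{lemma}

\begin{proof}
Suppose not. The lifted ray is asymptotic to the axes of $\tau$ and is not contained in one of them, so it misses the strip. Say $y>h$. By convexity and Lemma~\ref{lem-exc}, $y$ decreases to $h$, while $|\psi|$ is positive and decreases to $0$. Also $\int_0^\infty|\psi|\,dt<\infty$.

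Consider the vertical segment from $(x(t),h)$ to $(x(t),y(t))$. By periodicity, $k$ vanishes on it at the heights at which the ray crosses the lines $x=x(t)+n\ell$, $n\ge0$. These heights are $O(|\psi(t)|)$ apart. As $k$ is smooth and nonnegative, $k\ll\psi(t)^2$ on the segment. So $|\dot\psi|\ll\psi^2$. Hence $\log|\psi|$ is bounded, a contradiction.
\end{proof}

We come to the main estimate of this section.

\begin{lemma} \label{lem-J}
In the situation of Lemma~\ref{lem-exc}, suppose that the orbit starts on $\partial U_\delta(B)$. Let $j$ be a positive nonincreasing solution of $j''=kj$ along it, with $j(0)=1$. Then $j(t)\ll r(t)^{-1-a+\eps}$ for any $\eps\in(0,1)$, uniformly in the orbit and in $j$.
\end{lemma}

\begin{proof}
As $j$ is nonincreasing, it suffices to treat $t\le T/2$ with $t$ and $T$ large. Let $\gamma$ be the lifted geodesic, and take Fermi coordinates $(t,n)$ along $\gamma$, with metric $H^2dt^2+dn^2$.

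By Lemma~\ref{lem-exc}, $\tau\gamma$ has a tangent vector within $O(t^{-1-a})$ of $\dot\gamma(t)$. So for large $t\le T/2$ it is a graph $n=f(t)$ with $|f|+|f'|\ll t^{-1-a}$. The geodesic equation for this graph is
\[
f''=HH_n+\frac{H_t}{H}f'+2\frac{H_n}{H}f'^2 .
\]
The ends of the normal segment from $\gamma(t)$ to $\tau\gamma$ have heights $y(t)$ and $y(t')$, where $t'=t+O(1)$. By convexity, the segment lies in $Z(y(t))\cup Z(y(t'))$. So $|\nabla k|\ll t^{-2+a+\eps}$ on it, and $k=k(\gamma(t))+O(t^{-3+\eps})$. Since $H_{nn}=kH$, at the point $(t,f(t))$ we have
\[
H=1+O(t^{-2+\eps}f^2),\quad H_n=\bigl(k(\gamma(t))+O(t^{-3+\eps})\bigr)f,\quad H_t=O(t^{-2+a+\eps}f^2).
\]
Therefore
\begin{equation} \label{eq-f}
f''=(k\circ\gamma+e)f,\qquad|e(t)|\ll t^{-3+\eps}.
\end{equation}
In particular $|f''|\ll t^{-3-a+\eps}$. The mean value theorem on $[t/2,t]$ then gives $|f'(t)|\ll t^{-2-a+\eps}$. So it is enough to show that $j\ll|f|+t|f'|$.

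Fix $t_0$ so large that $\int_{t_0}^{T/2}u|e(u)|\,du\le\frac12$ for all orbits. We claim that $|f(t_0)|\ge c$ for some constant $c>0$ once $T$ is large. Otherwise, in the limit there is a geodesic $\gamma$ that starts on $\partial U_\delta(B)$, is asymptotic to the axes of $\tau$, and meets $\tau\gamma$. Asymptotic geodesics that meet coincide. So $\gamma$ is an axis of $\tau$, which is impossible.

Let $t\in[t_0,T/2]$. If $|f(t)|\ge c\,j(t)$, we are done. Otherwise let $t_1\in[t_0,t)$ be the last time at which $|f|=c\,j$. Let $J$ solve $J''=kJ$ with $J(t_1)=0$ and $J'(t_1)=1$. Then $jJ'-j'J\equiv j(t_1)$, and $J$ is convex on $[t_1,t]$. Hence
\[
j(u)J'(u)\le j(t_1),\qquad J(u)\le uJ'(u),\qquad u\in[t_1,t].
\]
Put $W=fJ'-f'J$. Then $|W(t_1)|=c\,j(t_1)$, and by~\eqref{eq-f}, $|W'(u)|=|efJ|\le c\,j(t_1)\,u|e(u)|$. It follows that
\[
\tfrac12c\,j(t_1)\le|W(t)|\le\bigl(|f(t)|+t|f'(t)|\bigr)\,j(t_1)/j(t),
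\]
as required.
\end{proof}

\section{Proof of Proposition~\ref{prop-bands}}
\label{sec-bands}

For small $\eta>0$, let $O=\{k>\eta\}\neq\emptyset$ and $L_\eta=\frac1{10}\eta^{-1/2}\ge\diam S$. Define
\[
A(\lambda,L)=\{\omega\in M:d(\gamma_\omega(t),O)\ge\lambda\text{ for }0\le t\le L\}.
\]

\begin{lemma} \label{lem-strip}
$\mu(A(\lambda,L_\eta))\ll\lambda^{-53}L_\eta^{-1/2}$, uniformly in $\eta$ and $\lambda\in(0,1]$.
\end{lemma}

\begin{proof}
Let $\Phi(\lambda)=\sup_{0<L\le L_\eta}L^{1/2}\mu(A(\lambda,L))$. This vanishes for $\lambda>\diam S$. Since $1.08^{53}>55$, it suffices to prove that
\begin{equation} \label{eq-Phi}
\Phi(\lambda)\le C+55\,\Phi(1.08\lambda)\quad\text{for }\lambda\le\diam S,
\end{equation}
with $C$ independent of $\eta$. Only $L\ge1$ needs to be considered.

Fix $p\in X$, and let $E$ be the set of directions at $p$ that lie in $A(\lambda,L)$. For $\omega\in E$, the $\lambda$-neighbourhood of $\gamma_\omega[0,L]$ is convex, lies within $2L_\eta$ of $p$, and has $k\le\eta$. Hence $\|d\exp_p\|\le5\sinh\frac15<1.01$ on its preimage. Set $\lambda'=\lambda/1.01$. Then in the Euclidean plane $T_pX$, the $\lambda'$-neighbourhood of the segment $[0,L\omega]$ misses $\exp_p^{-1}O$.

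Choose a maximal $2\lambda'/L$-separated subset of $E$, with $n$ points say. Then $|E|\le4n\lambda'/L$. These points divide the circle into $n$ gaps, and at most $63$ of the gaps have angle greater than $\frac1{10}$. To a gap of angle $\alpha\le\frac1{10}$, associate the number $T\in\{L/2,L/4,\dots\}$ with $\lambda'/2<T\alpha\le\lambda'$. Note that $T>5\lambda'$.

Let $\omega$ lie in the middle half of this gap, let $t\in[T,\frac32T]$, and let $|z-t\omega|<1.1\lambda'$. The segment from $t\omega$ to $z$ stays within $2T\le L$ of the origin. If $z$ lies in the sector spanned by the gap, then its distance to one of the two sides is at most $|z|\alpha/2<\lambda'$. If not, the segment crosses a side at distance at least $t\sin(\alpha/4)>0.12\lambda'$ from $t\omega$, so again $z$ is within $\lambda'$ of a side. In both cases $\exp_pz\notin O$. Since $\exp_p^{-1}$ is $1$-Lipschitz, we conclude that $g_T\omega\in A(1.08\lambda,T/2)$.

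The middle halves are disjoint, and each has length greater than $\lambda'/(4T)$. Counting gaps gives
\[
L|E|\le252\lambda+16\sum_TT\,\bigl|\{\omega\in T_p^1X:g_T\omega\in A(1.08\lambda,T/2)\}\bigr| .
\]
Integrate over $p$ in a fundamental domain and use invariance of $\mu$. This yields
\[
L^{1/2}\mu(A(\lambda,L))\le C+16\sqrt2\sum_{i\ge1}2^{-i/2}\,\Phi(1.08\lambda),
\]
which implies~\eqref{eq-Phi}.
\end{proof}

Let $S_\infty$ be the set of points at which $k$ vanishes to infinite order.

\begin{lemma} \label{lem-closed}
The geodesics contained in $S_\infty$ are closed and have bounded length.
\end{lemma}

\begin{proof}
Fix $\lambda$ small, and choose $\eta$ so that $L=L_\eta=\lambda^{-500}$. By Taylor's theorem, the $3\lambda$-neighbourhood of $S_\infty$ misses $O$.

Let $\gamma$ be a lift of a geodesic in $S_\infty$. For $i\in\Z$, let $D_i\subset M$ consist of the vectors having a lift $\omega$ with $d(\gamma_\omega(t),\gamma(i+t))\le\lambda$ for $0\le t\le L$. Then $D_i\subset A(\lambda,L)$. By convexity and the bound on $d\exp$ above, $D_i$ contains every vector based within $\lambda/4$ of $\gamma(i)$ that makes an angle at most $\lambda/(4L)$ with the direction to $\gamma(i+L)$. So $\mu(D_i)\gg\lambda^3/L$. By Lemma~\ref{lem-strip}, at most $O(\lambda^{-306})$ of the sets $D_i$ can be pairwise disjoint.

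Put $L'=\lambda^{-400}$. For each $i\in\Z$, two of the sets with indices in $[i,i+L']$ intersect. So there are $\tau_i\in\Gamma$ and $q_i\in[1,L']$ such that
\[
d(\tau_i\gamma(t),\gamma(t+q_i))\le2\lambda\quad\text{for }t\in[i+L',i+L].
\]
Clearly $\tau_i\ne{\rm id}$. For $t=i+L'+1$, both $\tau_i\tau_{i+1}\gamma(t)$ and $\tau_{i+1}\tau_i\gamma(t)$ lie within $4\lambda$ of $\gamma(t+q_i+q_{i+1})$. As $\lambda$ is small, $\tau_i$ and $\tau_{i+1}$ commute.

Centralisers of nontrivial elements of $\Gamma$ are cyclic, so all the $\tau_i$ are powers of one element $\sigma$. Their translation lengths are at most $L'+1$, so only finitely many powers occur. A common power of them has bounded displacement along $\gamma$, and therefore fixes both endpoints of $\gamma$. Hence $\gamma$ is an axis of $\sigma$, and it projects to a closed geodesic of length at most $L'+1$.
\end{proof}

\begin{pfof}{Proposition~\ref{prop-bands}}
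First we show that each band $B$ is open in $\Deg$. Suppose that $\omega_n\in\Deg\setminus B$ converges to a point of $B$. By Lemma~\ref{lem-ray} with time reversed, the backward orbit of $\omega_n$ leaves $U_\delta(B)$. The exit times tend to infinity. Any limit of the exit points lies in $\Deg\cap\,\partial U_\delta(B)$ and contradicts Lemma~\ref{lem-ray}.

Now let $\gamma$ be a flat geodesic that is not contained in $S_\infty$. In Fermi coordinates along $\gamma$, we can write $k=y^m\tilde k$ with $\tilde k$ smooth and $\tilde k(x_0,0)\neq0$ for some $x_0$. Near $(x_0,0)$, the zero set of $k$ is an arc of $\gamma$. So the orbit of $\dot\gamma$ is open in $\Deg$.

By Lemma~\ref{lem-closed}, all other flat geodesics belong to bands. Thus the compact set $\Deg$ is partitioned into relatively open sets, each of which is a band or a single orbit. There are finitely many of them, and each is compact. A compact orbit is periodic, and so belongs to a band.
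\end{pfof}

In particular $\mu(\Deg)=0$, and the flow is ergodic by~\cite{Pesin}, in agreement with~\cite{RRW}.

\section{Distortion estimates}
\label{sec-dist}

Let $\kappa^s,\kappa^u:M\to[0,\infty)$ be the curvatures of the stable and unstable horocycles. They are continuous, and along orbits $\dot\kappa^u=k-(\kappa^u)^2$ and $\dot\kappa^s=(\kappa^s)^2-k$. The stable Jacobi field along $\gamma_\omega$ is $j_\omega(t)=\exp(-\int_0^t\kappa^s(g_u\omega)\,du)$.

If $\kappa^s(\omega)=0$, then $k$ vanishes along the forward ray of $\omega$. The orbit then converges to a band, so $\omega\in\Deg$ by Lemma~\ref{lem-ray}. Hence $\kappa^s$, and likewise $\kappa^u$, is bounded away from zero on compact subsets of $\Reg$.

For distinct $p,q\in X$, let $\Theta(p,q)$ be the value at $q$ of the solution of $J''=kJ$ along $[p,q]$ that has $J=0$ and $J'=1$ at $p$. It is symmetric in $p,q$. Let $\kappa_p(z)$ be the curvature at $z$ of the circle with centre $p$. It is bounded for $d(p,z)\ge1$, and it is at least the curvature of the corresponding horocycle. Constancy of the Wronskian gives
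\begin{equation} \label{eq-Theta}
\Theta(p,q)=\Theta(p,z)\,\Theta(z,q)\,\bigl(\kappa_p(z)+\kappa_q(z)\bigr)\quad\text{for $z$ interior to }[p,q].
\end{equation}

\begin{lemma} \label{lem-dist}
Let $Q\subset\Reg$ be compact. Suppose that $d(z,q)\ge1$ and that the vector $\omega$ at $z$ pointing to $q$ projects into $Q$. Then, uniformly in $z$ and $q$,
\[
\int_0^\infty j_\omega^2\,dt\ll1,\qquad|\nabla_z\kappa_q(z)|\ll1,\qquad|\nabla_z\log\Theta(z,q)|\ll1 .
\]
\end{lemma}

\begin{proof}
Write $j=j_\omega$. We claim that
\begin{equation} \label{eq-key}
\int_0^\infty\Bigl(j^2+\frac{|\nabla k|\,j}{\kappa^u+\kappa^s}\Bigr)\,dt\ll1 .
\end{equation}
Choose $\delta$ with $U_\delta\cap Q=\emptyset$. By an excursion we mean a maximal time interval, of length greater than $1$, that is spent in $U_\delta$. At all other times the orbit lies in a fixed compact subset of $\Reg$, where the integrand is $O(\kappa^sj)$. These times contribute $O(1)$, because $\int_0^\infty\kappa^sj\,dt\le1$.

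Consider an excursion starting at time $t_i$, and let $r$ be as in Lemma~\ref{lem-exc}. The derivative of $1/\kappa^u$ is at most $1$, and that of $1/\kappa^s$ is at least $-1$. So $1/(\kappa^u+\kappa^s)\ll r$. By Lemmas~\ref{lem-exc} and~\ref{lem-J} with $\eps=\frac14$, the integrand is $O(j(t_i)\,r^{-3/2})$. The excursion therefore contributes $O(j(t_i))=O(\int_{t_i}^{t_i+1}\kappa^sj\,dt)$. Summing over excursions proves~\eqref{eq-key}.

The derivatives of $\kappa_q(z)$ and $\log\Theta(z,q)$ in the direction away from $q$ are $k-\kappa_q^2$ and $\kappa_q$, which are bounded. Now move $z$ at unit speed along the circle with centre $q$. The variation field along $[z,q]$ is the solution $\tilde j$ that equals $1$ at $z$ and $0$ at $q$, and $0\le\tilde j\le j$. The variation of $k$ is $\tilde j\,\partial_\perp k$. By variation of constants and~\eqref{eq-Theta}, the derivatives of $\kappa_q(z)$ and $\log\Theta(z,q)$ are
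\[
\int_{[z,q]}\tilde j^3\,\partial_\perp k\,dt\qquad\text{and}\qquad\int_{[z,q]}\frac{\tilde j\,\partial_\perp k}{\kappa_z+\kappa_q}\,dt .
\]
Both are bounded by~\eqref{eq-key}.
\end{proof}

Fix $\omega_0\in T^1X$ projecting into $\Reg$, with footpoint $o$, and let $\delta>0$ be small. By a {\em chain} we mean a sequence of distinct $\Gamma$-translates $\omega_i$ of $\omega_0$. A geodesic {\em follows} the chain if its tangent vector passes within $O(\delta)$ of each $\omega_i$ in turn.

\begin{lemma} \label{lem-close}
There exists $\theta\in(0,1)$ such that two geodesics following a chain $\omega_{i-n},\dots,\omega_{i+n}$ have tangent vectors within $O(\theta^n)$ of each other as they pass $\omega_i$. The same holds if they start at a common point and follow $\omega_{i'},\dots,\omega_{i+n}$ from there, where $i'\le i$.
\end{lemma}

\begin{proof}
Join the two geodesics by a short segment at each end of the chain, and interpolate by the geodesics between corresponding points of these segments. By convexity, all of them follow the chain. So the integrals of $\kappa^s$ and $\kappa^u$ along them increase by a definite amount at each element of the chain. On an interpolating segment $[0,T]$, the normal variation field at time $t$ is $O(\exp(-\int_0^t\kappa^s)+\exp(-\int_t^T\kappa^u))$, and the first term is absent if the initial point is fixed. Its derivative satisfies the same bound, by the Jacobi equation. Integrating over the family gives the result.
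\end{proof}

By~\cite[Lemma~III.3.1]{Ballmann}, if $I^-,I^+\subset\partial X$ are small enough open arcs around the endpoints of $\gamma_{\omega_0}$, then each pair in $\overline{I^-}\times\overline{I^+}$ is joined by a geodesic passing within $\delta$ of $\omega_0$. This geodesic is not flat, so it is unique. We call $I^-\times I^+$ a {\em box} at $\omega_0$. Let $\cL$ be the Liouville measure on the space of oriented geodesics of $X$, so that locally $\mu$ is a constant multiple of $\cL\times dt$.

\begin{prop} \label{prop-cross}
Let $I^-\times I^+$ be a box at $\omega_0$, and let $J_1^\pm,J_2^\pm\subset I^\pm$ be arcs. Suppose that all geodesics in $I^-\times(J_1^+\cup J_2^+)$ follow a common chain $\omega_0,\dots,\omega_n$, where $n\ge0$. Then, after increasing $\theta<1$,
\[
\Bigl|\log\frac{\cL(J_1^-\times J_1^+)\,\cL(J_2^-\times J_2^+)}{\cL(J_1^-\times J_2^+)\,\cL(J_2^-\times J_1^+)}\Bigr|\ll\theta^n .
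\]
In particular, on a box, $\cL$ is comparable to the product of its marginals.
\end{prop}

\begin{proof}
Let $J_T$ denote the radial projection of an arc $J$ to the circle of radius $T$ about $o$. For geodesics that meet this circle at $p$ and $q$, at angles $\alpha$ and $\alpha'$ to the normal, $d\cL=\cos\alpha\cos\alpha'\,\Theta(p,q)^{-1}\,dp\,dq$. For $p\in I^-_T$ and $q\in I^+_T$, the angles tend to zero uniformly as $T\to\infty$. So
\[
\cL(J^-\times J^+)=\lim_{T\to\infty}\int_{J^-_T}\int_{J^+_T}\frac{dq\,dp}{\Theta(p,q)} .
\]
It therefore suffices to show, for large $T$ and $p_i\in(J_i^-)_T$, $q_j\in(J_j^+)_T$, that
\begin{equation} \label{eq-cross}
\sum_{i,j=1}^2(-1)^{i+j}\log\Theta(p_i,q_j)\ll\theta^{n'},\qquad n'=[n/3].
\end{equation}

The four segments $[p_i,q_j]$ follow the chain. By Lemma~\ref{lem-close}, they contain points $z_{ij}$ near $\omega_{n'}$ that lie within $O(\theta^{n'})$ of $z=z_{11}$. Apply~\eqref{eq-Theta} at $z_{ij}$, and use Lemma~\ref{lem-dist} to replace $z_{ij}$ by $z$ in each factor. The factors $\Theta$ cancel, and the sum in~\eqref{eq-cross} becomes
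\[
\sum_{i,j}(-1)^{i+j}\log\bigl(\kappa_{p_i}(z)+\kappa_{q_j}(z)\bigr)+O(\theta^{n'}).
\]
These curvatures are bounded above and below, so it remains to show that $\kappa_{q_1}(z)-\kappa_{q_2}(z)\ll\theta^{n'}$.

Let $\gamma_i$ be the geodesic from $z$ to $q_i$, and let $j_i$ be the solution along it that equals $1$ at $z$ and $0$ at $q_i$. Let $t_1$ be the time at which $\gamma_1$ passes $\omega_{2n'}$. By Lemma~\ref{lem-close} and convexity, $d(\gamma_1(t),\gamma_2(t))\ll\theta^{n'}$ for $t\le t_1$. Also $j_i(t_1)+|j_i'(t_1)|\ll\theta^{n'}$. Integrating $(j_1'j_2-j_1j_2')'=(k\circ\gamma_1-k\circ\gamma_2)j_1j_2$ over $[0,t_1]$ gives
\[
|\kappa_{q_1}(z)-\kappa_{q_2}(z)|\ll\theta^{n'}+\theta^{n'}\int_0^{t_1}j_1j_2\,dt\ll\theta^{n'},
\]
by Lemma~\ref{lem-dist}. The final statement is the case $n=0$, $J_2^\pm=I^\pm$.
\end{proof}

\part{Mixing rates for the geodesic flow}
\label{part-rates}

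In this part, we show that the geodesic flow satisfies the hypotheses of Theorem~\ref{thm-renewal}, and we evaluate the no-return term. The exponent $\beta$ is the one defined in Section~\ref{sec-main}.

\section{Hitting times}
\label{sec-hit}

\begin{prop} \label{prop-hit}
Let $Q\subset\Reg$ be compact and let $D\subset M$ be open and nonempty. Then for $t_-,t_+\ge0$,
\[
\mu\bigl(\omega\in Q:g_u\omega\notin D\text{ for }-t_-\le u\le t_+\bigr)\ll(1+t_-)^{-\beta}(1+t_+)^{-\beta}.
\]
\end{prop}

\begin{proof}
We may suppose that $D$ is a ball. Let $D'$ be the concentric ball of half the radius.

First we reduce to the case $t_-=0$. Cover $Q$ by finitely many small sets, each swept out by short segments of the geodesics in a box. Two vectors in such a set with the same forward endpoint stay close for all positive times. If one avoids $D$ during $[0,t_+]$, then the other avoids $D'$. The same holds in negative time. By Proposition~\ref{prop-cross}, the measure in question is bounded by a sum of products of two one-sided quantities, with $D'$ in place of $D$. These two quantities are exchanged by time reversal.

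So let $t_-=0$ and $t_+=t$. Enlarging $Q$, we can take $Q=M\setminus U_\delta$, with $\delta$ so small that $g_u\overline{U_\delta}\subset U$ for $|u|\le1$. Let $Q'\subset\Reg$ be a compact neighbourhood of $Q$, and fix $\lambda>0$ small. Let $B_\lambda(\omega,n)$ be the set of vectors whose geodesic stays within $\lambda$ of $\gamma_\omega$ during $[0,n]$. Write $\Theta_n(\omega)=\Theta(\gamma_\omega(0),\gamma_\omega(n))$.

Suppose that $\omega,g_n\omega\in Q$ and $n\ge2$. By Lemma~\ref{lem-dist}, $\Theta(p,q)\asymp\Theta_n(\omega)$ when $p,q$ lie within $O(\lambda)$ of the two ends of $\gamma_\omega[0,n]$. The map $(\omega',u)\mapsto(\gamma_{\omega'}(0),\gamma_{\omega'}(u))$ takes $\mu\times du$ to a constant multiple of $dp\,dq/\Theta(p,q)$. Using convexity, we obtain
\begin{equation} \label{eq-ball}
\mu(B_{\lambda/2}(\omega,n))\asymp\mu(B_{2\lambda}(\omega,n))\asymp1/\Theta_n(\omega).
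\end{equation}

Fix a large integer $T$. For $\omega\in Q$, let $n(\omega)$ be the least integer $n\ge T$ with $g_n\omega\in Q$. Among the vectors in $Q$ that have $n(\omega)=n$ and avoid $D$ during $[0,T]$, choose a maximal set $\mathcal S_n$ that is $\lambda$-separated over the time interval $[0,n]$. Put
\[
a_n=\sum_{\omega\in\mathcal S_n}1/\Theta_n(\omega).
\]
For fixed $n$, the balls $B_{\lambda/2}(\omega,n)$, $\omega\in\mathcal S_n$, are disjoint. An orbit starting in one of them lies in $Q'$ at times $0$ and $n$, avoids $D'$ during $[0,T]$, and lies in $U$ during $(T,n)$. If it starts in such balls for two values $n<n'$, then $\min\{n-T,n'-n\}\ll1$ by Lemma~\ref{lem-exc}. So the whole family of balls has multiplicity bounded independently of $T$. By~\eqref{eq-ball},
\[
A=\sum_na_n\ll\mu(\omega:g_u\omega\notin D'\text{ for }0\le u\le T),
\]
with a constant independent of $T$. By ergodicity, $A\to0$ as $T\to\infty$. For fixed $T$, Corollary~\ref{cor-flux} applied to $g_TQ'$ gives $\sum_{n\ge t}a_n\ll t^{-\beta}$.

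Now let $\omega\in Q$ be a recurrent vector that avoids $D$ during $[0,t]$, where $t\ge2T$. Cut its orbit into consecutive pieces of lengths $n_1=n(\omega)$, $n_2=n(g_{n_1}\omega)$, and so on. Stop at the first $j$ with $n=n_1+\dots+n_j\ge t/2$. The $i$th piece stays within $\lambda$ of the orbit of some $\omega_i\in\mathcal S_{n_i}$. All vectors with the same sequence $\omega_1,\dots,\omega_j$ lie in $B_{2\lambda}(\omega,n)$. By~\eqref{eq-ball},~\eqref{eq-Theta} and Lemma~\ref{lem-dist}, this ball has measure at most $C^j\prod_i\Theta_{n_i}(\omega_i)^{-1}$, with $C$ independent of $T$.

Choose $T$ so that $CA<1$. Since some $n_i\ge t/(2j)$, the total measure is at most
\[
\sum_{j\ge1}C^j\,jA^{j-1}\sum_{n\ge t/(2j)}a_n\ll t^{-\beta},
\]
as required.
\end{proof}

\section{A Gibbs-Markov first return map}
\label{sec-model}

\paragraph{The cross-section}
Let $c$ be a simple closed geodesic. Its lifts form a locally finite family of disjoint geodesics, no two of which share an endpoint. Infinitely many primitive free homotopy classes cross $c$, so by Proposition~\ref{prop-bands} some closed geodesic crosses $c$ and is not flat. Choose a vector $\omega_0$ tangent to a lift of it, projecting outside $\overline U$, whose footpoint $o$ lies on no lift of $c$.

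Let $c_-$ and $c_+$ be lifts of $c$ crossed by $\gamma_{\omega_0}$ in the distant past and future. Let $I^\pm$ be the open arcs that they cut off on the side away from $o$. Then $I^-\times I^+$ is a box at $\omega_0$, with $\delta$ as small as we wish. It consists of the geodesics that cross $c_-$ and then $c_+$.

Let $b_\xi$ be the Busemann function of $\xi\in\partial X$, decreasing towards $\xi$, with $b_\xi(o)=0$. On the geodesic $(\eta,\xi)\in I^-\times I^+$, take the tangent vector at the point where $b_\x\xi=0$. These vectors form a set $\tilde\Sigma$ within $O(\delta)$ of $\omega_0$. It projects injectively to a cross-section $\Sigma\subset M\setminus\overline U$.

\begin{prop} \label{prop-model}
The first return map to $\Sigma$ and its return time give a suspension flow, isomorphic to $(g_t,\mu)$, that satisfies~\eqref{eq-GM}. Moreover $\|v\|_N\ll\|v\|_{C^{N+1}}$ for $v\in C^{N+1}(M)$.
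\end{prop}

\begin{proof}
{\em Markov property.}
The lifts of $c$ crossed between $c_-$ and $c_+$ are the same for all geodesics in the box. So there are constants $n_\pm$ such that $c_+$ is the $n_+$th lift crossed after $\tilde\Sigma$, and $c_-$ is the $n_-$th lift crossed before it.

Suppose that an orbit passes through $\tilde\Sigma$ and later through $\tau\tilde\Sigma$. In the sequence of lifts that it crosses, $\tau c_-$ and $\tau c_+$ come the same number of places after $c_-$ and $c_+$. This number is positive, because only the identity preserves both $c_-$ and $c_+$. Hence
\[
\tau\overline{I^+}\subset I^+,\qquad\tau^{-1}\overline{I^-}\subset I^- .
\]
So the geodesics that pass through $\tilde\Sigma$ and then $\tau\tilde\Sigma$ are exactly those in $I^-\times\tau I^+$.

The arcs $\tau I^+$ that arise in this way are either nested or have disjoint closures, and larger arcs correspond to earlier returns. Let $\cA$ be the set of $\tau$ for which $\tau I^+$ is maximal. The first return map is $(\eta,\xi)\mapsto(\tau^{-1}\eta,\tau^{-1}\xi)$ on $I^-\times\tau I^+$, $\tau\in\cA$. A sequence $y\in Y=\cA^\Z$ determines points
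\[
\xi=\bigcap_ny_0\cdots y_nI^+,\qquad\eta=\bigcap_ny_{-1}^{-1}\cdots y_{-n}^{-1}I^- ,
\]
since the lifts bounding these arcs leave every compact set. This identifies the shift $F$ with the first return map on a subset of $\Sigma$ of full measure. Let $\nu$ be $\cL$, normalised on the box. By ergodicity, the suspension is isomorphic to $(g_t,\mu)$. The return time $\varphi(y)=-b_\xi(y_0o)$ depends only on $\xi$, and so is defined on $\bar Y$. As $\Sigma$ is small, $\inf\varphi>0$.

\vspace{1ex}\noindent{\em Distortion.}
For $\tau\in\cA$ and an arc $J\subset I^+$, invariance of $\cL$ gives
\[
\frac{\bar\nu(\tau J)}{\bar\nu(J)}=\frac{\cL(\tau^{-1}I^-\times J)}{\cL(I^-\times J)} .
\]
By Proposition~\ref{prop-cross}, the logarithm of this ratio varies by $O(\theta^n)$ as $J$ ranges over the subarcs of $y_0\cdots y_{n-1}I^+$, uniformly in $\tau$. Letting $J$ shrink to a point gives the potential $p$ and its estimate in~\eqref{eq-GM}.

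\vspace{1ex}\noindent{\em Regularity.}
Suppose that $y_i=y_i'$ for $|i|\le n$. The two geodesics follow a common chain $\omega_{-n},\dots,\omega_{n+1}$, so by Lemma~\ref{lem-close} they are $O(\theta^n)$ apart near $\omega_0$. By the same lemma, the directions to $\xi$ and $\xi'$ from any point near $o$ differ by $O(\theta^n)$. Hence $b_\xi-b_{\xi'}=O(\theta^n)$ near $o$. So the two vectors in $\tilde\Sigma$ are $O(\theta^n)$ apart, and the same holds for their next returns.

It follows that $|\varphi(y)-\varphi(y')|\ll\theta^n$. By convexity, the two orbits are $O(\theta^n)$ apart for $0\le u\le\varphi(y)+1$. This proves the estimates for $\varphi$ and for $\|v\|_N$.

\vspace{1ex}\noindent{\em Tails.}
The set $D=\bigcup_{-1<u<0}g_u\Sigma$ is open. Let $\omega\in\Sigma$ with $\varphi(\omega)>t$, and let $0<u<\min\{1,\inf\varphi\}$. Then $g_u\omega$ lies in a fixed compact subset of $\Reg$ and avoids $D$ during $[0,t-2]$. By Proposition~\ref{prop-hit}, $\nu(\varphi>t)\ll t^{-\beta}$.
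\end{proof}

\begin{prop} \label{prop-approx}
Approximate eigenfunctions are absent.
\end{prop}

\begin{proof}
Take distinct $\sigma,\tau\in\cA$ and $\cA_0=\{\sigma,\tau\}$. Let $z=\sigma^\infty$ and $z_j=\sigma^j\tau^\infty$ in $\bar Y$, with corresponding points $\xi,\xi_j\in I^+$. Define
\[
D_{n,j}=\varphi_n(\sigma^nz)-\varphi_n(\sigma^nz_j)-\varphi_n(\tau^nz)+\varphi_n(\tau^nz_j).
\]
By~\eqref{eq-GM}, $D_{n,j}=D_j+O(\theta^n)$ for some $D_j$, uniformly in $j$.

In terms of $f=b_\xi-b_{\xi_j}$, we have $D_{n,j}=f(\sigma^{-n}o)-f(\tau^{-n}o)$. Along the segment from $\tau^{-n}o$ to $\sigma^{-n}o$, the derivative of $f$ is $\cos\alpha_j-\cos\alpha$, where $\alpha,\alpha_j$ are the angles that the directions to $\xi,\xi_j$ make with the segment. For large $n$, the arc $I^+$ lies on one side of the geodesic containing this segment. So $|D_{n,j}|$ is the $\cL$-measure of the geodesics that cross the segment and end in the arc $[\xi,\xi_j]$. Letting $n\to\infty$, we obtain Otal's formula~\cite{Otal}
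\[
|D_j|=\cL(J\times[\xi,\xi_j]),
\]
where $J\subset I^-$ is the arc between the repelling fixed points of $\sigma$ and $\tau$.

Now $[\xi,\xi_j]=\sigma^j[\xi,\xi_0]$. By Proposition~\ref{prop-cross} and~\eqref{eq-GM}, $|D_j|\asymp e^{jp(z)}$. Here $p(z)<0$, since the arcs shrink to a point. Hence there exists $c_0>0$ such that for every large $|b|$ we can choose $j$ with $c_0\le|bD_j|\le1$.

Suppose that there are approximate eigenfunctions in $\cF_{\theta_1}$, where we may take $\theta_1\ge\theta$. Evaluate the inequality in Definition~\ref{def-approx} at the four points occurring in $D_{n,j}$. The values of $f_b$ at $\sigma^nz$ and $\sigma^nz_j$ differ by $O(|b|\theta_1^n)$, and likewise for $\tau$. The values at $z$ and $z_j$ cancel. Therefore
\[
e^{ibD_j}=1+O(|b|^{-\alpha}+|b|\theta_1^n),
\]
where $\alpha$ and $n/\log|b|$ are as large as we wish. The error tends to zero as $|b|\to\infty$, which contradicts the choice of $j$.
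\end{proof}

\section{Proofs of the main results}
\label{sec-proofs}

\begin{pfof}{Theorem~\ref{thm-main}(a)}
By Propositions~\ref{prop-model} and~\ref{prop-approx}, Theorem~\ref{thm-renewal} applies with $q=\beta-\eps$. Here $E_t$ is the set of vectors whose orbit misses $\Sigma$ during $(0,t]$. It contains $N_t$, because $\Sigma\cap U=\emptyset$.

Let $D$ be as in the proof of Proposition~\ref{prop-model}, and let $Q=\bigcup_{|u|\le2}g_u(M\setminus U)$. If $\omega\in E_t\setminus N_t$, then its orbit avoids $D$ during $[0,t-1]$, and $g_i\omega\in Q$ for some integer $i\in[0,t-1]$. By Proposition~\ref{prop-hit},
\[
\mu(E_t\setminus N_t)\ll\sum_{0\le i\le t-1}(1+i)^{-\beta}(t-i)^{-\beta}\ll t^{-\beta}.
\]
So $E_t$ can be replaced by $N_t$.
\end{pfof}

\begin{pfof}{Theorem~\ref{thm-weights}}
(a) Let $a=2/m$. For an orbit near $B$, set $Y(u)=t^ay(tu)$ and $P(u)=t^{1+a}\psi(tu)$. We have $G_y=c(x)y^{m+1}+O(y^{m+2})$, where $c$ is $\ell$-periodic with mean $k_B$. While $(Y,P)$ stays bounded,~\eqref{eq-flow} gives
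\[
Y'=P+o(1),\qquad P'=c(x)Y^{m+1}+o(1),\qquad x'=t(1+o(1)).
\]
By averaging, $(Y,P)$ converges as $t\to\infty$ to the solution of $Y''=k_BY^{m+1}$ with the same initial data. The convergence is uniform on compact subsets of the interval of existence.

If this interval contains $[-\frac12,\frac12]$, then the initial vector lies in $g_{t/2}N_t(B)$ for large $t$. If the solution blows up in $(-\frac12,\frac12)$, then it does not, by Lemma~\ref{lem-exc}. The remaining initial data form a null set. Moreover $(Y,P)$ is bounded on $g_{t/2}N_t(B)$. By dominated convergence,
\[
p_B(t)\sim\frac{\ell A}{2\pi|S|}\,t^{-1-2a},
\]
where $A$ is the area of the set of initial data whose solution exists on $[-\frac12,\frac12]$.

To compute $A$, let $E=\frac12P^2-k_BY^{m+2}/(m+2)$. Each level $E\ne0$ consists of two orbits. Each of them has lifetime
\[
T(E)=\sqrt2\,\Bigl(\frac{m+2}{k_B}\Bigr)^{1/(m+2)}I_\pm\,|E|^{-1/b},
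\]
where $\pm$ is the sign of $E$. Since $dY\,dP=dE\,du$,
\[
A=2\int_\R\max\{T(E)-1,0\}\,dE=\frac{2^{1+b/2}}{b-1}\Bigl(\frac{m+2}{k_B}\Bigr)^{2/m}(I_+^b+I_-^b).
\]

\vspace{1ex}\noindent(b)
Since $\Omega$ vanishes to infinite order on $[0,h]$, we have $h(t)\gg t^{-\eps'}$ for all $\eps'>0$. Also $h(t)\to h$. So the last assertions follow from the displayed inequalities.

For the lower bound, let $J=\{\Omega\le t^{-2-2\eps}\}$. By~\eqref{eq-interp}, $|\ddot y|\ll t^{-2-\eps}$ while $y\in J$. During that time, and up to time $t$, $y$ differs from a linear function by $O(t^{-\eps})=o(|J|)$. Hence $N_t(B)$ contains all vectors with small $\psi$ for which $y$ and $y+t\sin\psi$ lie in $J$ at distance at least $Ct^{-\eps}$ from its ends. By~\eqref{eq-flow}, these have measure $(1-o(1))\,\ell|J|^2/(2\pi|S|t)$.

For the upper bound, let $J=\{\Omega\le t^{-2+2\eps}\}$. Fix $\eps'>0$ small and put $t'=(1-2\eps')t$. By Lemma~\ref{lem-exc}, for large $t$ an orbit starting in $g_{\eps't}N_t(B)$ has $y\in J$ during $[0,t']$, and $x$ advances by $t'+O(t^{-1/2})$ in that time. Two such geodesics starting at the same point are therefore at most $(1+o(1))|J|$ apart at time $t'$. As $K\le0$, the angle between them is at most $(1+o(1))|J|/t'$. Hence $p_B(t)\le(1+o(1))\,\ell|J|^2/(2\pi|S|t')$. Now let $\eps'\to0$.
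\end{pfof}

\begin{pfof}{Theorem~\ref{thm-main}(b)}
By Theorem~\ref{thm-weights}, the error term in part~(a) is $o(\sum_Bp_B(t))$. So it suffices to show for each band that
\begin{equation} \label{eq-band}
\int_{N_t(B)}v\;w\circ g_t\,d\mu=p_B(t)\bigl(P_B(t)+o(1)\bigr).
\end{equation}

Suppose that $h>0$. The orbits in $N_t(B)$ that stay in the flat strip during $[0,t]$ are straight lines. We parametrise them by $x(0)\in\R/\ell\Z$ and by $y_0=y(0)$, $y_1=y(t)$ in $[0,h]$. Then $d\mu=(1+o(1))\,dx\,dy_0\,dy_1/(2\pi|S|t)$. By Theorem~\ref{thm-weights}(b), the rest of $N_t(B)$ has measure $o(p_B(t))$. Along these lines $\psi=O(1/t)$ and $x(t)=x(0)+t+O(1/t)$. This gives~\eqref{eq-band}.

Suppose that $h=0$. By Corollary~\ref{cor-flux} and Theorem~\ref{thm-weights}, the set of vectors in $N_t(B)$ that leave $U$ during $[-\sqrt t,t+\sqrt t]$ has measure $O(t^{-3/2-2a})=o(p_B(t))$. The same bound holds for $N_t(B)\,\triangle\,g_uN_t(B)$ when $0\le u\le\ell$. So in~\eqref{eq-band} we may replace the integrand by
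\[
\frac1\ell\int_0^\ell v\circ g_u\;w\circ g_{t+u}\,du,
\]
and restrict to orbits that stay in $U$ during $[-\sqrt t,t+\sqrt t]$. By Lemma~\ref{lem-exc}, such an orbit is within $o(1)$ of $B$ during $[0,t+\ell]$. Also $|\dot x-1|\ll r^{-3/2}$ with $r\gg\sqrt t$, so $x(t)=x(0)+t+o(1)$. The new integrand is therefore $P_B(t)+o(1)$, uniformly.
\end{pfof}

\begin{pfof}{Corollary~\ref{cor-main}}
If there are no bands, then the flow is Anosov~\cite{Eberlein73} and mixes exponentially~\cite{Liverani}, and all three statements hold.

Otherwise, choose a smooth $v$ of mean $1$ that vanishes on $\Deg$. Theorem~\ref{thm-main}(b), applied to $v-1$, gives $\rho_{v,v}(t)\sim\sum_Bp_B(t)$. For general smooth observables it gives $\rho_{v,w}(t)\ll\sum_Bp_B(t)$. By Theorem~\ref{thm-weights}, $t^{-3}\ll p_B(t)\ll t^{-1}$, and $p_B(t)=o(1/t)$ exactly when $h_B=0$. This proves~(a) and~(b).

For~(c), the variance equals $2\int_0^t(t-u)\rho_{v,v}(u)\,du$, and
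\[
\rho_{v,v}(u)=\frac{1}{2\pi|S|\,u}\sum_B\ell_Bh_B^2P_B(u)+o(1/u).
\]
The result follows because $P_B$ is periodic with mean $\bar v_B^2$.
\end{pfof}

\end{document}
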